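# Boundedness of $F$-regular Fano varieties of fixed index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that strongly $F$-regular log Fano pairs of fixed dimension and Cartier index form a bounded family in each positive characteristic. This is Batyrev's conjecture for strongly $F$-regular singularities.

**Contents.** 1. Introduction · 2. Preliminaries · 3. Very ample multiples · 4. $F$-regularity in bounded degree · 5. Fibrations with bounded fibres · 6. The volume of a fibred pair · 7. Proof of (1.3) and (1.1)

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $p>0$.

**Theorem 1.1.** *Fix positive integers $n$ and $r$ and a prime $p$. Let $\mathfrak D$ be the set of log pairs $(X,\Delta)$ in characteristic $p$ such that*

1. *$X$ is projective of dimension $n$,*
2. *$(X,\Delta)$ is strongly $F$-regular, and*
3. *$-r(K_X+\Delta)$ is an ample Cartier divisor.*

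*Then $\mathfrak D$ is bounded.*

In characteristic zero, with kawamata log terminal in place of strongly $F$-regular, this statement was conjectured by Batyrev. It was proved for smooth varieties in [KMM92], for threefolds in [Bo01], and in general in [HMX14]. Birkar [Bi19], [Bi21] later replaced the bound on the index by a lower bound on log discrepancies.

In characteristic $p$, surfaces are covered by [Al94] and smooth threefolds by classification, see [Ta26]. Singular threefolds are treated in [Zh17], [Da18] and [Sa24], for $p>5$ and under further hypotheses, and in [Ji26], for large $p$. In arbitrary dimension, Luo [Lu26] proved boundedness for globally $F$-regular Fano varieties whose global $F$-signature is bounded away from zero.

Theorem (1.1) holds for every $n$ and every $p$, and $p$ may divide $r$. Its hypothesis on singularities is purely local. When $\Delta=0$, it is satisfied by smooth points, toric singularities, tame quotient singularities and Gorenstein $F$-rational singularities. We do not assume that $X$ is $F$-split or satisfies Kodaira vanishing; both can fail even for smooth Fano varieties [LR97], [To19]. The proof uses neither resolution of singularities nor the minimal model program.

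Two examples show the role of the hypotheses. The surfaces $\mathbb P(1,1,m)$ are strongly $F$-regular and have anticanonical volume $(m+2)^2/m$, so the bound on the index cannot be dropped. The projective cone over an ordinary elliptic curve of degree $m$ is a Gorenstein $F$-pure Fano surface of volume $m$, so $F$-purity is not enough.

Our constants depend on $p$, and the argument does not cover kawamata log terminal singularities which fail to be $F$-regular.

**Question 1.2.** *Does (1.1) hold for all kawamata log terminal pairs in every characteristic?*

Put $L=-(K_X+\Delta)$. We deduce (1.1) from the following result, whose main assertion is (2).

**Theorem 1.3.** *There are positive constants $b$, $C$ and $\delta$, depending only on $n$, $r$ and $p$, such that for every $(X,\Delta)\in\mathfrak D$,*

1. *$bL$ is very ample,*
2. *$L^n\le C$, and*
3. *$(X,\Delta+G)$ is strongly $F$-regular whenever $0\le G\sim_{\mathbb Q}sL$ and $s\le\delta$.*

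A projective space over a finite field contains only finitely many subvarieties of bounded degree. So (1.3) also shows that, over a given finite field, there are only finitely many geometrically integral strongly $F$-regular Fano varieties of given dimension and index.

### 1.1. Sketch of the proof of (1.3)

Suppose that $H$ is a very ample multiple of $L$, and impose $\ell$ conditions at a point on sections of $(n+1)^nH$. The trace of Frobenius shows that subvarieties of degree greater than $\ell$ can be removed from the base locus, see (3.4). This is a version of the method of Siu [Si96] and Demailly [De96] for cutting down base loci; compare also the estimates for Hilbert functions in [CP99].

To prove (1), let $hL$ be the least base point free multiple of $rL$. If $h$ is large, then every positive dimensional subvariety has large degree with respect to $hL$, and (3.4) shows that a smaller multiple is already free. Rescaling by a critical multiple is a device of Tsuji [Ts07], see also [HMX13].

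As in [HMX14] and [Bi19], we prove (2) by passing to a covering family of bounded subvarieties and bounding a threshold on them. In characteristic $p$ an arbitrary covering family will not do, since it may be inseparable and its members may have bad singularities. We apply (3.4) at the generic point of $X$ to obtain a rational fibration whose generic fibre $Y$ has bounded degree, counted with its geometric multiplicity. For related fibrations in characteristic zero, see [EKL95] and [HK03].

We also need to know that $L$ is very positive in the directions transverse to $Y$. If $K$ is the function field of the base, this takes the form
$$
\sigma K\subset K^q\cdot H^0(X,wL),
$$
where $\sigma$ is a non-zero rational function, $q$ is a power of $p$, and $w/q$ is small. This inclusion replaces adjunction and the canonical bundle formula. It implies that $Y$ carries the structure of a strongly $F$-regular log Fano pair over $K$.

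By counting $F$-jumping numbers, we show that this pair remains strongly $F$-regular after adding any effective divisor $\mathbb Q$-linearly equivalent to $sL$, for a uniform $s>0$. Finally, consider the linear systems on $X$ which have no base point on $Y$, and let $\lambda$ be the supremum of their normalised multiplicities at a fixed smooth point. If $L^n$ is too large, the trace of Frobenius produces such a system with normalised multiplicity greater than $\lambda$. This contradiction gives (2).

## 2. Preliminaries

### 2.1. Notation and conventions

Besides $k$, we use ground fields $K$ which are finitely generated over $k$. Varieties over $K$ are integral, but not necessarily geometrically reduced. Degrees and dimensions of vector spaces are computed over $K$. A *log pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier. A set of log pairs is *bounded* if the couples $(X,\operatorname{Supp}\Delta)$ all occur as geometric fibres of one projective family over a scheme of finite type over $\mathbb F_p$.

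We always write $Q=p^e$. The ideal generated by the $Q$-th powers of the elements of $I$ is $I^{[Q]}$. A product of subspaces of a field means the set of sums of products.

Let $X$ be a normal variety over $K$. It is a localisation of a normal variety over $k$. Fix a non-zero rational differential form $\theta$ of top degree over $k$, and put $K_X=\operatorname{div}\theta$. If $\mathcal C$ is the Cartier operator, then
$$
\varphi(f)=\mathcal C(f\theta)/\theta
$$
is an additive operator on the function field, with $\varphi(f^pg)=f\varphi(g)$. We regard all sheaves $\mathcal O_X(D)$ as subsheaves of the function field. For every Weil divisor $D$,
$$
\varphi^e\bigl(\mathcal O_X(K_X+QD)\bigr)\subset\mathcal O_X(K_X+D).\tag{2.1.1}
$$
If $K=k$ and $f$ is regular at a smooth closed point $o\notin\operatorname{Supp}K_X$, then the formula for $\mathcal C$ on monomials gives
$$
\operatorname{mult}_o\varphi^e(f)\ge\frac{\operatorname{mult}_of}{Q}-\dim X.\tag{2.1.2}
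$$

### 2.2. Test modules

Let $\Gamma$ be a $\mathbb Q$-Cartier divisor on $X$, not necessarily effective. We write $\tau_X(\Gamma)$, or $\tau(\Gamma)$, for the parameter test module $\tau(\omega_X,\Gamma)$ divided by $\theta$. It is a non-zero coherent subsheaf of the function field. On an affine open set where $N\Gamma=\operatorname{div}g$, it is the smallest of the modules
$$
\sum_{e\ge0}\varphi^e\bigl(h\,g^{\lceil Q/N\rceil}\mathcal O_X\bigr),
$$
as $h$ ranges over the non-zero rational functions.

**Lemma 2.2.1.**

1. *If $D$ is Cartier, then $\tau(\Gamma+D)=\tau(\Gamma)(-D)$.*
2. *If $G\ge0$ is $\mathbb Q$-Cartier, then $\tau(\Gamma+G)\subset\tau(\Gamma)$, and $\tau(\Gamma+\epsilon G)=\tau(\Gamma)$ for all sufficiently small $\epsilon>0$.*
3. *$\varphi(\tau(p\Gamma))=\tau(\Gamma)$.*
4. *If $(X,\Delta)$ is a log pair, then $\tau(K_X+\Delta)$ is its test ideal. It equals $\mathcal O_X$ if and only if the pair is strongly $F$-regular.*
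5. *Let $y$ be a regular point of codimension $c$, and let $G$ be effective near $y$, of multiplicity $m$. Then $\tau(K_X+G)_y\subset\mathfrak m_y^{\lfloor m\rfloor-c+1}$, and $\tau(K_X+G)_y=\mathcal O_{X,y}$ if $m<1$. In particular, $\tau(\Gamma)$ agrees with $\mathcal O_X(K_X-\lfloor\Gamma\rfloor)$ in codimension one.*
6. *Let $f\colon Y\to X$ be a $k$-morphism of normal varieties, possibly over different ground fields, which identifies their function fields. Using the same form $\theta$ on both, we have $\tau_X(\Gamma)\cdot\mathcal O_Y\subset\tau_Y(f^*\Gamma)$.*

*Proof.* The description above and (1–5) are standard; see [HT04], [BMS08], [STZ12, §2] and [BST15, §2]. For (6), work locally and choose $h$ which computes $\tau_Y(f^*\Gamma)$. The module on $X$ defined by $h$ contains $\tau_X(\Gamma)$ and is contained in the module on $Y$ defined by $h$. ∎

The next lemma is the usual global generation statement, cf. [Ke08], [Mu13] and [Sc14]. We need the description of the generators.

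**Lemma 2.2.2.** *Let $X$ be a normal projective variety of dimension $d$ over $K$. Let $H$ be ample and base point free, and let $M$ be a Cartier divisor such that $M-\Gamma$ is ample. For all $e\gg0$, the sheaf $\tau(\Gamma)(M+dH)$ is generated by*
$$
\varphi^e\Bigl(H^0\bigl(X,\tau(Q\Gamma)(QM+QdH)\bigr)\Bigr).
$$

*Proof.* The sheaf $\mathcal G=F^e_*\tau(Q(\Gamma-M))$ surjects onto $\tau(\Gamma)(M)$. For $0<i\le d$, the sheaf $\tau(Q(\Gamma-M-(d-i)H))$ is one of finitely many coherent sheaves, twisted by a large multiple of an ample divisor. Serre vanishing gives $H^i(X,\mathcal G((d-i)H))=0$. Hence $\mathcal G(dH)$ is globally generated, by Castelnuovo–Mumford regularity. ∎

**Definition 2.2.3.** An *$r$-Fano pair* over $K$ is a projective strongly $F$-regular log pair $(X,\Delta)$ over $K$ such that $rL$ is ample and Cartier, where $L=-(K_X+\Delta)$.

For such a pair, $\tau(-(t+1)L)=\mathcal O_X(tL)$ whenever $r$ divides $t$. Strong $F$-regularity is preserved by smooth morphisms and by localisation. So an $r$-Fano pair over $k$ remains one over every finitely generated extension of $k$, and an $r$-Fano pair over $K$ remains one after a finitely generated purely transcendental extension.

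### 2.3. Degrees

Let $W$ be a projective variety of positive dimension. The generic member of an ample base point free linear system on $W$ is defined over a purely transcendental extension. It is integral, and its generic point lies over that of $W$, because the incidence variety is a projective bundle over $W$.

**Lemma 2.3.1.**

1. *If $H$ is ample and base point free on a projective variety $Y$ of dimension $d$ over $K$, then $h^0(Y,mH)\le H^d\binom{m+d}{d}$ for $m\ge0$.*
2. *Let $H$ be very ample on a projective variety over an algebraically closed field. A section of $mH$ of multiplicity greater than $mD$ at a smooth point $y$ vanishes on every subvariety through $y$ of degree at most $D$.*

*Proof.* For (1), restrict to the generic member of $|H|$ and use induction on $d$ and $m$.

For (2), suppose that the section does not vanish on such a subvariety. Cutting by general hyperplanes through $y$ gives a curve through $y$, of degree at most $D$, on which it does not vanish. This contradicts Bézout's theorem. ∎

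## 3. Very ample multiples

In this section we prove:

**Theorem 3.1.** *There is a positive multiple $b$ of $r$, depending only on $n$, $r$ and $p$, such that $bL$ is very ample for every $r$-Fano pair of dimension $n$ over $k$.*

In (3.2–3.4), $(X,\Delta)$ is an $r$-Fano pair of dimension $n$ over $K$. The first lemma is a variant of the lifting arguments in [MS14] and [CTX15].

**Lemma 3.2.** *Let $\mathfrak a$ be the base ideal of a subspace $U\subset H^0(X,mL)$, where $m$ is a positive multiple of $r$. Let $Z$ be a finite subscheme supported at isolated zeros of $\mathfrak a$. Suppose that $s>0$ and*
$$
\varphi^e\bigl(\mathfrak a^{\lceil sQ\rceil}\tau(-QL)\bigr)\subset I_Z\qquad\text{for }e\gg0 .
$$
*Then $H^0(X,tL)\to H^0(Z,\mathcal O_Z(tL))$ is surjective for every multiple $t\ge sm$ of $r$.*

*Proof.* If $\mathcal G$ is a coherent sheaf, then $\bigoplus_j\mathfrak a^j\mathcal G(jmL)$ is a quotient of $\mathcal G\otimes\operatorname{Sym}U$. Serre vanishing on $X\times\operatorname{Spec}\operatorname{Sym}U$ therefore gives $i_0$ such that
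$$
H^1\bigl(X,\mathfrak a^j\mathcal G(jmL+irL)\bigr)=0\qquad\text{for all }j\ge0,\ i\ge i_0 .
$$
Put $j=\lceil sQ\rceil$ and $\mathcal T=\tau(-Q(t+1)L)$. Then $\mathcal T=\mathcal G(jmL+irL)$, where $\mathcal G=\tau(-uL)$ for some $0\le u<r$, and $ir\ge Q-m-r$. Thus $H^1(X,\mathfrak a^j\mathcal T)=0$ for $e\gg0$.

The part of $\mathcal T/\mathfrak a^j\mathcal T$ supported on $Z$ is a direct summand, so all its sections lift to $H^0(X,\mathcal T)$. We have $\varphi^e(\mathcal T)=\mathcal O_X(tL)$. By hypothesis, $\varphi^e$ induces a map from this summand onto $\mathcal O_Z(tL)$. ∎

We use the following observation twice. Let $\mathfrak b$ be an ideal of finite colength in the local ring at a closed point of $X$. Then, for a positive integer $u$,
$$
\mathfrak b^{(n+u)Q}\subset(\mathfrak b^u)^{[Q]}\qquad\text{for }e\gg0.\tag{$*$}
$$
Indeed, the residue field is infinite, so $\mathfrak b$ has a reduction $\mathfrak q$ with $n$ generators. For large $e$ we have $\mathfrak b^{(n+u)Q}\subset\mathfrak q^{(n+u-1)Q}\subset(\mathfrak q^u)^{[Q]}$.

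**Lemma 3.3.**

1. *The hypothesis of (3.2) holds with $s=n+1$ if $Z$ is reduced.*
2. *If $K=k$ and $mL$ is base point free, where $m$ is a positive multiple of $r$, then $tL$ is very ample for every multiple $t\ge2(n+2)m$ of $r$.*

*Proof.* For any ideal $J$ we have $\varphi^e(J^{[Q]}\tau(-QL))=J$. By $(*)$, we may therefore take $s=n+u$ if $I_Z\supset\mathfrak m_z^u$ at every $z\in Z$. This gives (1).

In (2), the morphism defined by $|mL|$ is finite. So any two points lie in the finite base locus of a subsystem of $|2mL|$. Apply (3.2), with $s=n+2$, to each subscheme of length two. ∎

From now on, $a=(n+1)^n$.

**Lemma 3.4.** *Let $H=bL$ be very ample, where $r$ divides $b$. Let $x$ be a closed point, let $J$ be an $\mathfrak m_x$-primary ideal with $\dim_K\mathcal O_X/J\le\ell$, and let $d\ge0$. Suppose that every subvariety through $x$ of dimension greater than $d$ has degree greater than $\ell$.*

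*Then the base locus of $H^0(X,J(aH))$ has dimension at most $d$ at $x$.*

*Proof.* Put $a_j=(n+1)^j$ and let $B_j$ be the base locus of $H^0(X,J(a_jH))$. As $H$ is base point free, $B_{j+1}\subset B_j$. It is enough to show that if $W$ is a component of $B_j$ through $x$, of dimension $w>d$, then $W\not\subset B_{j+1}$.

Make a purely transcendental extension and intersect $W$ with $w$ generic hyperplanes. We obtain a reduced finite scheme $Z$, of degree $\deg W$, which misses the other components of $B_j$. Let $U$ be spanned by $H^0(X,J(a_jH))$ and the $a_j$-th powers of the equations of these hyperplanes. Then $Z$ is isolated in the base locus of $U$. By (3.2) and (3.3),
$$
H^0(X,a_{j+1}H)\longrightarrow H^0(Z,\mathcal O_Z(a_{j+1}H))
$$
is surjective. The subspace $H^0(X,J(a_{j+1}H))$ has codimension at most $\ell<\deg W$. So one of its elements does not vanish on $Z$, and $W\not\subset B_{j+1}$. ∎

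*Proof of (3.1).* Let $q=p^{e_0}$ be the least power of $p$ which is at least $4(n+1)(n+2)a$. Let $h$ be the least positive multiple of $r$ such that $hL$ is base point free. We will show that $h\le rq^n$. By (3.3), we may then take $b=2(n+2)rq^n$.

Suppose that $h>rq^n$. The divisor $H=2(n+2)hL$ is very ample. As $rL$ is Cartier, every positive dimensional subvariety has $H$-degree greater than $q^n$.

Fix a closed point $x$. We use the following form of the splitting ideals of [AE05]:
$$
I_e=\{\,f\in\mathcal O_{X,x}\mid\varphi^e(f\,\tau(-QL)_x)\subset\mathfrak m_x\,\}.
$$
By (3) of (2.2.1), we have $\mathfrak m_x^{[Q]}\subset I_e\subset\mathfrak m_x$ and $I_e^{[p]}\subset I_{e+1}$.

We check that $I_e$ has colength at most $Q^n$. The pairing $(f,g)\mapsto\varphi^e(fg)(x)^Q$ on $\mathcal O_{X,x}\times\tau(-QL)_x$ is $k$-bilinear, with left kernel $I_e$. So if $f_1,\dots,f_\ell$ is a basis modulo $I_e$, there are $g_1,\dots,g_\ell$ such that the matrix $\bigl(\varphi^e(f_ig_j)(x)\bigr)$ is the identity. By Nakayama's lemma,
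$$
F^e_*\mathcal O_{X,x}\longrightarrow\mathcal O_{X,x}^{\oplus\ell},\qquad f\longmapsto(\varphi^e(fg_j))_j,
$$
is surjective. Comparing ranks gives $\ell\le Q^n$.

Let $\mathfrak a$ be the base ideal of $H^0(X,I_{e_0}(aH))$. By (3.4), $x$ is an isolated zero of $\mathfrak a$. By $(*)$, at $x$ we have
$$
\mathfrak a^{(n+1)Q/q}\subset\mathfrak a^{[Q/q]}\subset I_{e_0}^{[Q/q]}\subset I_e\qquad\text{for }e\gg0 .
$$
Thus (3.2) applies with $Z=\{x\}$, $s=(n+1)/q$ and $m=2(n+2)ah$. Since $sm\le h/2\le h-r$, the point $x$ is not a base point of $(h-r)L$. As $x$ is arbitrary, this contradicts the choice of $h$. ∎

## 4. $F$-regularity in bounded degree

We will apply the next result to a generic fibre, so it matters that $K$ may be imperfect.

**Theorem 4.1.** *Fix positive integers $n$, $r$ and $D$, and put*
$$
\delta(D)=p^{-rN},\qquad\text{where}\qquad N=D\binom{r(n+1)+n}{n}.
$$
*Let $(Y,\Lambda)$ be an $r$-Fano pair of dimension $d\le n$ over $K$, and put $L=-(K_Y+\Lambda)$. Suppose that $H=bL$ is base point free, where $b$ is a positive multiple of $r$, and that $H^d\le D$.*

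*If $0\le G\sim_{\mathbb Q}sL$ and $s\le\delta(D)$, then $\tau(G-L)=\mathcal O_Y$. Equivalently, $(Y,\Lambda+G)$ is strongly $F$-regular.*

The proof uses two ideas from [BMS08], see also [MZ13]. A bound on the degrees of generators bounds the number of $F$-jumping numbers, and $p$ times a jumping number is again a jumping number. Here we keep track of $r$ families of test modules at once.

*Proof.* We may assume that $d>0$. By (2.2.2), $\tau(0)((d+1)H)$ has a non-zero section, so $K_Y+(d+1)H$ is linearly equivalent to an effective divisor. For $1\le u\le r$ we get
$$
\tau(-uL)\subset\mathcal O_Y(K_Y+\lceil uL\rceil)\subset\mathcal O_Y((1-u)K_Y)\hookrightarrow\mathcal O_Y((u-1)(d+1)H).
$$
For $j\ge-1$, put
$$
c_j=\sum_{u=1}^rh^0\bigl(Y,\tau(p^jG-uL)((d+1)H)\bigr).
$$
Each summand is non-increasing in $j$, and (2.3.1) gives $0\le c_j\le rN$. If $j\le rN$, then $p^js\le1$, so all the sheaves in this sum are globally generated, by (2.2.2).

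Suppose that $\tau(G-L)\ne\mathcal O_Y$. We have $\tau(G/p^i-L)=\mathcal O_Y$ for large $i$. So, after dividing $G$ by a power of $p$, we may assume that
$$
\tau(G-L)\ne\tau(G/p-L).
$$
Then (3) of (2.2.1) gives
$$
\tau(p^jG-p^jL)\ne\tau(p^{j-1}G-p^jL)\qquad\text{for all }j\ge0 .
$$
Twisting by a Cartier divisor, we may replace $p^jL$ on both sides by $uL$, where $u\equiv p^j \pmod r$ and $1\le u\le r$. Global generation now gives $c_j<c_{j-1}$ for $0\le j\le rN$. This is impossible, as $c_{-1}\le rN$. ∎

## 5. Fibrations with bounded fibres

In this section and the next, $(X,\Delta)$ is an $r$-Fano pair of dimension $n$ over $k$, and $H=bL$ is very ample, with $b$ as in (3.1). Put
$$
E=k(X)\qquad\text{and}\qquad R_t=H^0(X,\mathcal O_X(\lfloor tL\rfloor))\subset E.
$$
The generic point of $X$ defines an $E$-rational point $x\in X_E$.

A subfield $k\subset K\subset E$ defines a morphism $\operatorname{Spec}E\to X_K$. We call the closure $Y_0$ of its image the *generic fibre of $X$ over $K$*. It is a projective variety over $K$ with function field $E$.

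**Theorem 5.1.** *Fix a positive integer $D$ and a real number $\eta>0$. There is an integer $D'$, depending only on $n$, $b$, $D$ and $\eta$, with the following property.*

*Suppose that $X_E$ contains a subvariety $W$ through $x$, of dimension $d<n$ and degree at most $D$. Suppose that every subvariety of $X_E$ through $x$ of dimension greater than $d$ has degree greater than $D'$. Then there is a subfield $k\subset K\subset E$ such that*

1. *the generic fibre $Y_0$ of $X$ over $K$ has dimension $d$ and degree at most $D^{n+1}$, and*
2. *there are a power $q>1$ of $p$, a multiple $w$ of $b$ with $0\le w\le\eta(q-1)$, and a non-zero element $\sigma\in E$, such that $\sigma K\subset K^qR_w$.*

*Proof.* Put $c=n-d$. Choose an integer $\rho>\max(aD,\,2abnD/\eta)$, and set
$$
N=\rho\bigl((a+n)D+n\bigr)\qquad\text{and}\qquad D'=\binom{N+n-1}{n}.
$$
Let $U=H^0(X_E,\mathfrak m_x^N(aH))$, with base ideal $\mathfrak a$ and base locus $B$. As $x$ is a smooth rational point, $\mathfrak m_x^N$ has colength $D'$. So $B$ has dimension at most $d$ at $x$, by (3.4).

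Let $\Omega$ be an algebraic closure of $E$. The components of $W_\Omega$ are conjugate over $E$, so they all contain $x$. By (2.3.1), they lie in $B_\Omega$. Hence $W$ is an irreducible component of $B$.

*Step 1. Every element of $U$ has multiplicity at least $\rho$ along $W$.*

Suppose not. Let $G$ be $1/\rho$ times the zero divisor of an element of smaller multiplicity. By (2.2.2), the ideal $\tau(G-L)$ becomes globally generated after twisting by $(a+n)H$. Near $x$, the variety $X_E$ is smooth and $\Delta$ is zero. So, by (5) of (2.2.1), this ideal is trivial at the generic point of $W$ and is contained in $\mathfrak m_x^{(a+n)D+1}$.

We obtain a section of $(a+n)H$ which does not vanish on $W$ and has multiplicity greater than $(a+n)D$ at $x$. This contradicts (2.3.1).

*Step 2. Construction of $K$.*

The closure of $W$ in $X\times X$ is a family of subschemes $W_y$ of $X$, parametrised by $X$, with $W_x=W_\Omega$. Let $\Phi$ be the Chow form of $W$, cf. [Ko96, I.3]. Its coefficients lie in $E$, and we scale it so that one of them is $1$. Let $K$ be the field generated over $k$ by these coefficients, and let $\pi$ be the rational map from $X$ to affine space which they define.

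Choose a smooth dense open subset $X^\circ\subset X$ on which $\pi$ is regular, such that for every $y\in X^\circ(\Omega)$:

- $W_y$ has pure dimension $d$, and has the same degree and the same number of irreducible components as $W_x$;
- every component of $W_y$ contains $y$; and
- $\pi(y)$ is the Chow form of the cycle $[W_y]$.

Let $V$ be a component of $W_\Omega$, with its reduced structure, and let $y\in V(\Omega)$ be general. As $x\in V$, we have $y\in X^\circ(\Omega)$. By Step 1, every element of $U$ has multiplicity greater than $aD$ at $y$. So every component of $W_y$ lies in $B_\Omega$, by (2.3.1). These components pass through $y$, and $B_\Omega$ coincides with $V$ near $y$. Therefore $W_y$ is supported on $V$.

It follows that $W_x$ is irreducible as well, and that $[W_y]=[W_x]=\mu[V]$ for some $\mu\le D$. In particular $\pi(y)=\pi(x)$. Conversely, if $y\in X^\circ(\Omega)$ and $\pi(y)=\pi(x)$, then $y\in\operatorname{Supp}W_y=V$. So $V$ is the closure of the geometric fibre of $\pi$ through $x$. In other words, $(Y_0)_\Omega$ is supported on $V$. Thus $Y_0$ has dimension $d$, and $K$ has transcendence degree $c$ over $k$.

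*Step 3. Proof of (1).*

Let $(A,\mathfrak m)$ be the local ring of $X_\Omega$ at the generic point of $V$. It is regular of dimension $c$.

Take $c$ general linear projections to $\mathbb P^{d+1}$. As $k$ is infinite, we may choose them over $k$. The equations $g_1,\dots,g_c$ of the images of $V$ have degree at most $D$ and generate $\mathfrak m$. The equation of the projected cycle $\mu[V]$ is obtained from $\Phi$ by a substitution defined over $k$. So, after scaling, each $g_i^\mu$ has coefficients in $K$. It vanishes on the support of $Y_0$, which is reduced over $K$. Hence
$$
(g_1^\mu,\dots,g_c^\mu)\subset I_{Y_0}A .
$$
The multiplicity of $(Y_0)_\Omega$ along $V$ is therefore at most $\mu^c$, and $\deg Y_0\le\mu^c\deg V\le D^{n+1}$.

*Step 4. A section in the socle.*

Let $q$ be a power of $p$ and put $J=I_{Y_0}^{[q]}A$. By Step 3, $J\supset\mathfrak m^{c\mu q}$. Let $\nu\ge0$ be the largest integer such that $\mathfrak a^\nu A\not\subset J$. By Step 1, $\mathfrak aA\subset\mathfrak m^\rho$, so that $\nu\le nDq/\rho$.

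Choose a product $\sigma_0\notin J$ of $\nu$ elements of $U$. Then $\mathfrak a\sigma_0\subset J$. As $V$ is a component of $B_\Omega$, there is an integer $M$, independent of $q$, such that $\mathfrak m^M\subset\mathfrak aA$. Multiplying $\sigma_0$ by a suitable monomial of degree less than $M$ in the $g_i$, we obtain
$$
\sigma_1\in R_w\otimes_k\Omega\qquad\text{with}\qquad\sigma_1\notin J\quad\text{and}\quad\mathfrak m\sigma_1\subset J .
$$
Here $w$ is a multiple of $b$, and
$$
w\le b(a\nu+MD)\le\frac{\eta q}2+bMD .
$$
Fix $q$ so large that $w\le\eta(q-1)$.

*Step 5. Proof of (2).*

The ring $A$ is a localisation of $E\otimes_k\Omega$, where the first factor consists of functions on $X$ and the second of scalars. In $E\otimes_kK$, the ideal $I$ of $Y_0$ is generated by the elements $z\otimes1-1\otimes z$, for $z\in K$. Hence
$$
(E\otimes_k\Omega)/I^{[q]}=E\otimes_{K^q}\Omega .
$$
By Step 2, this ring has a unique minimal prime, and its localisation there is $A/J$. It has no embedded primes, since it is finite and free over the domain $E_0\otimes_{K^q}\Omega$, where $E_0$ is generated by a transcendence basis of $E$ over $K^q$. So it injects into $A/J$.

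The image of $\sigma_1$ in $E\otimes_{K^q}\Omega$ is therefore non-zero and killed by $I$. Expanding in a basis of $\Omega$ over $K$, we find $\sigma_2\in R_w\otimes_kK$ whose image in $S=E\otimes_{K^q}K$ is non-zero and killed by $I$.

Let $z_1,\dots,z_c$ be a separating transcendence basis of $K$ over $k$. The monomials $z^\alpha$, with $0\le\alpha_i<q$, form a basis of $K$ over $K^q$. If $\xi_i=z_i\otimes1-1\otimes z_i$, then
$$
S=E[\xi_1,\dots,\xi_c]/(\xi_1^q,\dots,\xi_c^q).
$$
The socle of $S$ is spanned over $E$ by $\prod\xi_i^{q-1}$. So there is a non-zero $\sigma\in E$ such that, in $S$,
$$
\sigma_2=\sigma\prod_{i=1}^c\xi_i^{q-1}=\sum_\alpha\sigma z^\alpha\otimes z^{(q-1,\dots,q-1)-\alpha}.
$$
On the other hand, the coordinates of any element of $R_w\otimes_kK$, with respect to the $E$-basis $1\otimes z^\beta$ of $S$, lie in $K^qR_w$. Thus $\sigma z^\alpha\in K^qR_w$ for every $\alpha$, and (2) follows. ∎

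## 6. The volume of a fibred pair

**Theorem 6.1.** *Let $k\subset K\subset E$ be a subfield such that the generic fibre $Y_0$ has degree at most $D$. Let $\delta=\delta(D)$ be the constant of (4.1). Suppose that $\sigma K\subset K^qR_w$, where $0\ne\sigma\in E$, $q>1$ is a power of $p$, $w\ge0$ is a multiple of $b$, and $\eta=w/(q-1)$ satisfies*
$$
\eta\le\frac\delta2\qquad\text{and}\qquad\eta D<\frac1r .
$$
*Then $L^n\le\bigl(2(n+1)/\delta\bigr)^n$.*

Let $Y$ be the normalisation of $Y_0$ and let $d$ be its dimension. Let $L_Y$ and $H_Y$ be the pullbacks of $L$ and $H$. We use the same form $\theta$, and hence the same operator $\varphi$, on $X$ and $Y$. As $\sigma\in KR_w$,
$$
G_0=\frac{\operatorname{div}_Y\sigma+wL_Y}{q-1}\sim_{\mathbb Q}\eta L_Y
$$
is effective. Fix a smooth closed point $o\in X$ outside the supports of $K_X$ and $\Delta$. All multiplicities in this section are taken at $o$.

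The proof of (6.1) rests on the following lemma, which generates test modules on $Y$ by sections on $X$.

**Lemma 6.2.** *Let $u$ and $v$ be positive multiples of $r$, and let $\lambda,T\ge0$. Let $U\subset R_u$ be a subspace with no base point on $Y$, all of whose elements have multiplicity at least $\lambda u$. Let $0\ne g\in R_v$ have multiplicity at least $Tv$. For a rational number $0\le s\le1-\eta$, put*
$$
G=G_0+\frac sv(\operatorname{div}_Yg+vL_Y)\qquad\text{and}\qquad t=(n+1)b .
$$
*Then $\tau_Y(G-L_Y)(tL_Y)$ is contained in the $\mathcal O_Y$-module generated by the elements of $R_t$ of multiplicity at least $t\lambda+sT-n-1$.*

*Proof.* The system $U$ defines a finite morphism from $Y$ to a projective space. So the graded module
$$
\bigoplus_{m\ge0}H^0(Y,\tau_Y(-mL_Y))
$$
is finitely generated over $K\otimes_k\operatorname{Sym}U$. Let $f_i\in E$ be homogeneous generators, of degrees $m_i$. As $L$ is ample, there are a positive multiple $m_0$ of $r$ and a non-zero $f\in R_{m_0}$ such that
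$$
ff_i\in R_{m_0+m_i-1}\qquad\text{for all }i .
$$
Put $B=\operatorname{div}_Yf+m_0L_Y\ge0$. Choose a rational number $\epsilon>0$ such that $\epsilon m_0<1$ and
$$
\tau_Y(G+\epsilon B-L_Y)=\tau_Y(G-L_Y).
$$
Apply (2.2.2) with $M=(t-db)L_Y$. It shows that, for all $e\gg0$, the sheaf $\tau_Y(G-L_Y)(tL_Y)$ is generated by $\varphi^e(H^0(Y,\mathcal T))$, where
$$
\mathcal T=\tau_Y\bigl(Q(G+\epsilon B)-Q(t+1)L_Y\bigr).
$$

Take $Q$ to be a large power of $q$, and put
$$
\sigma_Q=\sigma^{(Q-1)/(q-1)},\qquad j=\lfloor sQ/v\rfloor,\qquad m=Q(t+1)-\eta(Q-1)-jv-m_0 .
$$
Then $m$ is an integer and $m\ge Qt-m_0$. We have
$$
Q(G+\epsilon B)\ge(Q-1)G_0+j(\operatorname{div}_Yg+vL_Y)+B,
$$
so that $\mathcal T\subset\sigma_Q\,g^jf\,\tau_Y(-mL_Y)$. Hence $H^0(Y,\mathcal T)$ lies in the $K$-span of the elements $\sigma_Qh$, where $h$ is a product of $g^jff_i$ and $(m-m_i)/u$ elements of $U$. Each such $h$ satisfies
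$$
h\in R_{Q(t+1)-1-\eta(Q-1)}\qquad\text{and}\qquad\operatorname{mult}_oh\ge Q(t\lambda+sT)-C_0,
$$
where $C_0$ does not depend on $Q$.

Iterating the inclusion $\sigma K\subset K^qR_w$ gives $\sigma_QK\subset K^QR_{\eta(Q-1)}$. Therefore
$$
\varphi^e(K\sigma_Qh)\subset K\cdot\varphi^e\bigl(R_{\eta(Q-1)}\,h\bigr).
$$
As $\Delta\ge0$,
$$
R_{\eta(Q-1)}\,h\subset R_{Q(t+1)-1}\subset H^0\bigl(X,K_X+Q(tL-K_X)\bigr).
$$
By (2.1.1), $\varphi^e(R_{\eta(Q-1)}h)$ is contained in $R_t$. By (2.1.2), its elements have multiplicity at least $t\lambda+sT-n-C_0/Q$. It remains to take $Q\ge C_0$. ∎

*Proof of (6.1).* Define $\Lambda$ by $K_Y+\Lambda=-L_Y$. We first show that $(Y,\Lambda)$ is an $r$-Fano pair.

Apply (6.2) with $U=R_b$ and $s=\lambda=T=0$. We get
$$
\tau_Y(K_Y+\Lambda+G_0)\subset\mathcal O_Y .
$$
In codimension one this says that $\Lambda+G_0\ge0$. If $d>0$, then
$$
G_0\cdot H_Y^{d-1}\le\eta D<\frac1r,
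$$
so every coefficient of $G_0$ is less than $1/r$. As $r\Lambda$ is integral, it follows that $\Lambda\ge0$. This is trivially true if $d=0$. By (6) of (2.2.1), $\mathcal O_Y\subset\tau_Y(-L_Y)$, so that $(Y,\Lambda)$ is strongly $F$-regular. Thus (4.1) applies to $(Y,\Lambda)$.

Let $\lambda_0$ be the supremum of the numbers $\lambda$ for which there are $u$ and $U$ as in (6.2). We have $\lambda_0\ge0$, as $R_b$ is base point free. We also have $\lambda_0\le L\cdot H^{n-1}<\infty$.

Let $0\le T<(L^n)^{1/n}$. By counting dimensions, there are a multiple $v$ of $r$ and a non-zero $g\in R_v$ of multiplicity at least $Tv$. Take $s=\delta/2$, and take any $u$, $U$ and $\lambda$ as in (6.2). Then $G\sim_{\mathbb Q}(\eta+s)L_Y$ and $\eta+s\le\delta$. So (4.1) gives $\tau_Y(G-L_Y)=\mathcal O_Y$.

By (6.2), the elements of $R_t$ of multiplicity at least $t\lambda+sT-n-1$ have no common zero on $Y$. By the definition of $\lambda_0$,
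$$
t\lambda_0\ge t\lambda+sT-n-1 .
$$
Letting $\lambda$ tend to $\lambda_0$, we obtain $T\le(n+1)/s$. Now let $T$ tend to $(L^n)^{1/n}$. ∎

## 7. Proof of (1.3) and (1.1)

*Proof of (1.3).* Assertion (1) is (3.1). Put $H=bL$.

We define integers $1=D_0\le D_1\le\dots\le D_n$ recursively. Given $D_d$, put
$$
\delta_d=\delta(D_d^{n+1})\qquad\text{and}\qquad\eta_d=\min\Bigl(\frac{\delta_d}2,\frac1{2rD_d^{n+1}}\Bigr).
$$
Let $D_{d+1}$ be the larger of $D_d$ and the constant $D'$ which (5.1) assigns to $D_d$ and $\eta_d$. These numbers depend only on $n$, $r$ and $p$.

Let $(X,\Delta)\in\mathfrak D$. Let $d$ be the largest integer such that $X_E$ contains a subvariety through $x$ of dimension $d$ and degree at most $D_d$. Such an integer exists, as the point $x$ has degree one.

If $d=n$, then $L^n\le H^n\le D_n$. If $d<n$, then every subvariety through $x$ of dimension $j>d$ has degree greater than $D_j\ge D_{d+1}$. So (5.1) provides a subfield which satisfies the hypotheses of (6.1), with $D=D_d^{n+1}$. Hence
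$$
L^n\le\Bigl(\frac{2(n+1)}{\delta_d}\Bigr)^n .
$$
This proves (2).

Assertion (3) follows from (1), (2) and (4.1), applied over $k$. ∎

*Proof of (1.1).* By (1.3), $H=bL$ is very ample and $H^n\le b^nC$. By (2.3.1), $h^0(X,H)$ is bounded. So $X$ is a subvariety of bounded degree in a fixed projective space.

By (2.2.2), $K_X+(n+1)H$ is linearly equivalent to an effective divisor. As $r\Delta$ is integral and $L$ is ample,
$$
(\operatorname{Supp}\Delta)\cdot H^{n-1}\le r\Delta\cdot H^{n-1}\le-rK_X\cdot H^{n-1}\le r(n+1)H^n .
$$
Reduced equidimensional subschemes of bounded degree in a fixed projective space form a bounded family [Kl71, §6]. Applying this to $X$ and to $\operatorname{Supp}\Delta$ shows that $\mathfrak D$ is bounded. ∎

## References

- [AE05] I. Aberbach and F. Enescu, *The structure of $F$-pure rings*, Math. Z. **250** (2005).
- [Al94] V. Alexeev, *Boundedness and $K^2$ for log surfaces*, Internat. J. Math. **5** (1994).
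- [Bi19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. **190** (2019).
- [Bi21] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. **193** (2021).
- [BMS08] M. Blickle, M. Mustață and K. Smith, *Discreteness and rationality of $F$-thresholds*, Michigan Math. J. **57** (2008).
- [BST15] M. Blickle, K. Schwede and K. Tucker, *$F$-singularities via alterations*, Amer. J. Math. **137** (2015).
- [Bo01] A. Borisov, *Boundedness of Fano threefolds with log-terminal singularities of given index*, J. Math. Sci. Univ. Tokyo **8** (2001).
- [CTX15] P. Cascini, H. Tanaka and C. Xu, *On base point freeness in positive characteristic*, Ann. Sci. Éc. Norm. Supér. **48** (2015).
- [CP99] M. Chardin and P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. **8** (1999).
- [Da18] O. Das, *On the boundedness of anti-canonical volumes of singular Fano 3-folds in characteristic $p>5$*, arXiv:1808.02102.
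- [De96] J.-P. Demailly, *Effective bounds for very ample line bundles*, Invent. Math. **124** (1996).
- [EKL95] L. Ein, O. Küchle and R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. **42** (1995).
- [HMX13] C. Hacon, J. McKernan and C. Xu, *On the birational automorphisms of varieties of general type*, Ann. of Math. **177** (2013).
- [HMX14] C. Hacon, J. McKernan and C. Xu, *ACC for log canonical thresholds*, Ann. of Math. **180** (2014).
- [HT04] N. Hara and S. Takagi, *On a generalization of test ideals*, Nagoya Math. J. **175** (2004).
- [HK03] J.-M. Hwang and J. Keum, *Seshadri-exceptional foliations*, Math. Ann. **325** (2003).
- [Ji26] X. Jiang, *Boundedness and Kawamata–Viehweg vanishing for threefolds of Fano type in large characteristics*, arXiv:2611.32354.
- [Ke08] D. Keeler, *Fujita's conjecture and Frobenius amplitude*, Amer. J. Math. **130** (2008).
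- [Kl71] S. Kleiman, *Les théorèmes de finitude pour le foncteur de Picard*, SGA 6, Exposé XIII, Lecture Notes in Math. **225**, Springer, 1971.
- [Ko96] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
- [KMM92] J. Kollár, Y. Miyaoka and S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. **36** (1992).
- [LR97] N. Lauritzen and A. P. Rao, *Elementary counterexamples to Kodaira vanishing in prime characteristic*, Proc. Indian Acad. Sci. Math. Sci. **107** (1997).
- [Lu26] H. Luo, *Effective boundedness of Fano varieties from global $F$-signature*, arXiv:2612.27458.
- [Mu13] M. Mustață, *The non-nef locus in positive characteristic*, in A celebration of algebraic geometry, Clay Math. Proc. **18**, 2013.
- [MS14] M. Mustață and K. Schwede, *A Frobenius variant of Seshadri constants*, Math. Ann. **358** (2014).
- [MZ13] M. Mustață and W. Zhang, *Estimates for $F$-jumping numbers and bounds for Hartshorne–Speiser–Lyubeznik numbers*, Nagoya Math. J. **210** (2013).
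- [Sa24] K. Sato, *Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic*, arXiv:2403.02596.
- [Sc14] K. Schwede, *A canonical linear system associated to adjoint divisors in characteristic $p>0$*, J. Reine Angew. Math. **696** (2014).
- [STZ12] K. Schwede, K. Tucker and W. Zhang, *Test ideals via a single alteration and discreteness and rationality of $F$-jumping numbers*, Math. Res. Lett. **19** (2012).
- [Si96] Y.-T. Siu, *Effective very ampleness*, Invent. Math. **124** (1996).
- [Ta26] H. Tanaka, *105 families of Fano threefolds in positive characteristic*, arXiv:2609.27942.
- [To19] B. Totaro, *The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay*, J. Algebraic Geom. **28** (2019).
- [Ts07] H. Tsuji, *Pluricanonical systems of projective varieties of general type. II*, Osaka J. Math. **44** (2007).
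- [Zh17] Z. Zhuang, *Weak boundedness of Fano threefolds with large Seshadri constants in characteristic $p>5$*, arXiv:1711.02803.
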